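\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}[thm]{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PA}{\mathbf{P}_{\!A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\epsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}

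\title{The Smallest Rational Point on a Random Conic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the heights of the rational points on a random soluble conic
over $\Q$, multiplied by Peyre's constant, converge to a Poisson process.
It follows that almost every soluble conic with coefficients of size $A$ has
its smallest point at height $A(\log A)^{-(\log 2)/2+o(1)}$. This is also the
threshold beyond which Manin's asymptotic formula holds for almost all such
conics.
\end{abstract}

\maketitle

\section{Introduction}
\label{s1}

Let $Q(\mathbf{x})=\sum_{1\leq i\leq j\leq 3}a_{ij}x_ix_j$ be a quadratic form
with integer coefficients. We write $\langle Q\rangle$ for the Euclidean norm
of its coefficient vector and $\Delta_Q$ for half the determinant of its
Hessian matrix, which is an integer. The smooth plane conics over $\Q$ with a
rational point correspond bijectively to the primitive isotropic forms with
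$\Delta_Q>0$. Let $\cQ(A)$ be the set of such forms with
$\langle Q\rangle\leq A$, and let $\PA$ be the uniform probability measure on
$\cQ(A)$. Serre~\cite{serre} and Hooley~\cite{hooley} proved the upper and the
lower bound, respectively, in
\begin{equation}
\label{SH}
\#\cQ(A)\asymp\frac{A^6}{\sqrt{\log A}}.
\end{equation}

Fix any norm $\|.\|$ on $\R^3$. The height $\|x\|$ of a point
$x\in\PP^2(\Q)$ is the norm of a primitive integer vector representing it.
Denoting by $Z(Q)$ the set of rational points on the conic $Q=0$, we put
\[
N(Q,B):=\#\{x\in Z(Q):\|x\|\leq B\},
\qquad
m(Q):=\min_{x\in Z(Q)}\|x\|.
\]
The limit
\[
c_Q:=\lim_{B\to\infty}N(Q,B)/B
\]
exists and equals Peyre's constant, see~\cite{fmt} and~\cite{peyre}.
The problem addressed in this paper is to find the size of $m(Q)$ for a
typical soluble conic.

Let us review what is known. Cassels~\cite{cassels} proved that
$m(Q)\ll\langle Q\rangle$ for every isotropic $Q$. For some families of Fano
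hypersurfaces, Elsenhans and Jahnel~\cite{ej1,ej2} proposed that the least
height is governed by the reciprocal of Peyre's constant. The statistical
form of the problem was studied by Le~Boudec~\cite{lb} and by Browning,
Le~Boudec and Sawin~\cite{bls}. They showed that the least anticanonical height
on a typical soluble Fano hypersurface is about as large as its coefficients,
conics and cubic surfaces being excluded. For conics,
\cite[Theorem~2]{lb} states that almost all $Q\in\cQ(A)$ satisfy
\begin{equation}
\label{LB}
\psi(\langle Q\rangle)<m(Q)\ll\langle Q\rangle
\qquad\text{whenever}\qquad
\psi(u)=o\big(u/\sqrt{\log u}\big).
\end{equation}
To our knowledge this is the best available result. It leaves the order of
magnitude of $m(Q)$ undetermined.

A related question is how large $B$ must be before $N(Q,B)$ is close to
$c_QB$. For the maximum norm, Sofos~\cite{sofos} bounded the difference by
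$O(B^{1/2}(\log B)\langle Q\rangle^5)$. Heath-Brown~\cite[Theorem~6]{hb}
obtained a smoothly weighted formula which takes effect once $B$ is somewhat
larger than $\langle Q\rangle^2/m(Q)$. Neither estimate yields an asymptotic
formula for $B\leq\langle Q\rangle$.

Our principal result gives the joint limit law of all the small heights.

\begin{mainthm}
\label{t1}
Let $0=t_0<t_1<\dots<t_r$ and let $k_1,\dots,k_r\geq0$ be integers. Then
\begin{multline*}
\lim_{A\to\infty}
\PA\Big(N(Q,t_j/c_Q)-N(Q,t_{j-1}/c_Q)=k_j\ \text{ for }1\leq j\leq r\Big)\\
=\prod_{j=1}^r\frac{(t_j-t_{j-1})^{k_j}}{k_j!}\exp(t_{j-1}-t_j).
\end{multline*}
In particular $\PA\big(c_Q\,m(Q)>t\big)\to\exp(-t)$ for every $t>0$.
\end{mainthm}

From this we deduce that neither side of~\eqref{LB} has the true order of
magnitude. Let $\omega(n)$ be the number of distinct primes dividing $n$ and put
\[
\cL:=\tfrac12\log\log A.
\]

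\begin{thm}
\label{t2}
One has
\[
\lim_{t\to\infty}\liminf_{A\to\infty}
\PA\Big(t^{-1}\leq\frac{2^{\omega(\Delta_Q)}m(Q)}{A}\leq t\Big)=1.
\]
Furthermore, for every $y\in\R$,
\[
\lim_{A\to\infty}
\PA\Big(\log\frac{A}{m(Q)}\leq\big(\cL+y\sqrt{\cL}\big)\log2\Big)
=\frac1{\sqrt{2\pi}}\int_{-\infty}^y\exp(-s^2/2)\dd s.
\]
Hence $m(Q)=A(\log A)^{-(\log2)/2+o(1)}$ for almost all $Q\in\cQ(A)$.
\end{thm}

The third result says that, for most conics, the asymptotic formula for
$N(Q,B)$ is valid as soon as its main term is large.

\begin{thm}
\label{t3}
For each $\eps>0$ there are $t,A_0>0$ such that
\[
\PA\big(c_QB\geq t\ \text{ and }\ |N(Q,B)-c_QB|>\eps c_QB\big)\leq\eps
\]
for all $A\geq A_0$ and all $B>0$.
\end{thm}

Take $B=A(\log A)^{-\gamma}$, for example. If
$\gamma<(\log2)/2=0.3465\ldots$ then $N(Q,B)=(1+o(1))c_QB$ for almost all
$Q\in\cQ(A)$, whereas if $\gamma>(\log2)/2$ then $N(Q,B)=0$ for almost all of
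them. We obtain no rates of convergence, and the method does not cover the
thinner family of diagonal conics.

The proof starts from the parametrisation of the conic by binary quadratic
forms, which turns rational points into primitive vectors of plane lattices,
as in~\cite{sofos} and~\cite{hb}. A conic gives rise to about
$2^{\omega(\Delta_Q)}$ such lattices, a fact made explicit
in~\cite[Theorem~1]{hb}. In the range of Theorem~\ref{t1} each lattice
contributes at most one point, and we show that these rare events are
essentially independent. Atypical discriminants are discarded in \S\ref{s2},
and the lattices are constructed in \S\ref{s3}. In \S\ref{s4} we control their
correlations of every order, using a theorem of Einsiedler, Margulis and
Venkatesh~\cite{emv}. The Poisson law on each closed orbit follows in
\S\ref{s5}, and in \S\ref{s6} we return to forms of bounded height.

Two further ingredients have precedents. Counting forms of given discriminant
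through the equidistribution of closed orbits is the method of Eskin and
Oh~\cite{eo}. Gamburd, Ghosh, Sarnak and Whang~\cite{ggsw} recently used it,
together with a separation of the squarefree part of the discriminant and the
multiplicativity of the masses, to count isotropic forms asymptotically.
Our Lemmas~\ref{vol}(i) and~\ref{fixedD}(i) are versions of steps in that
argument. Poisson laws for short lattice vectors have been derived from
multiple equidistribution, in a different setting, by Bj\"orklund and
Gorodnik~\cite{bg}.

{\bf Notation.}
The letter $p$ denotes a prime and $|.|$ the Euclidean norm. We put
$Q(v,w):=Q(v+w)-Q(v)-Q(w)$. The squarefull part of an integer $D$ is the
product of the prime powers $p^j\|D$ with $j\geq2$. Implied constants may
depend on $\|.\|$, on the test functions and on the order of the moment under
consideration. Any dependence on the parameters $q$ and $C$ introduced below is
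shown by a subscript.

\section{Preliminary estimates}
\label{s2}

Let $p$ be odd, suppose that $Q$ has rank $2$ modulo $p$, and let
$v\in\Z^3\setminus p\Z^3$ lie in its kernel modulo $p$. Computing in a basis of
$\Z_p^3$ that contains $v$ gives
\begin{equation}
\label{kernel}
\Delta_Q\equiv\beta\,Q(v)\pmod{p^2}\qquad\text{with } p\nmid\beta.
\end{equation}
If the rank modulo $p$ is at most $1$ then $p^2\mid\Delta_Q$.

\begin{lem}
\label{sieve}
Let $R\geq2$ and let $r\leq R^{1/2}$ be $1$ or a prime power. The number of
isotropic integer forms that lie in a given cube of side $R$ in $\R^6$ and in a
given class modulo $r$ is $O\big((R/r)^6(\log R)^{-1/2}\big)$.
\end{lem}

\begin{proof}
For odd $p$ there are $\frac12p^5+O(p^4)$ forms modulo $p$ of rank $2$ that are
irreducible over $\F_p$. Their only zeros modulo $p$ lie in the kernel.
A proportion $1-1/p$ of their lifts modulo $p^2$ have $p\|\Delta_Q$, and
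by~\eqref{kernel} these have no primitive zero modulo $p^2$.

Write the forms to be counted as $Q_1+rQ'$ with $Q_1$ fixed. Then $Q'$ lies in
a cube of side $R/r$, and for $p\nmid2r$ it avoids a proportion
$\varpi_p=1/(2p)+O(p^{-2})$ of the classes modulo $p^2$. The large sieve
modulo squares (see~\cite{serre} or~\cite[\S4]{ls}) bounds the number of $Q'$
by $O((R/r)^6/\Sigma)$, where
\[
\Sigma=\sum_{\substack{a\leq(R/r)^{1/4}\\ \gcd(a,2r)=1}}
\mu^2(a)\prod_{p\mid a}\frac{\varpi_p}{1-\varpi_p}\gg\sqrt{\log R}.
\qedhere
\]
\end{proof}

In the next proof we use the familiar device of enlarging a lattice at a prime
whose square divides the discriminant; compare~\cite{bhargava}.

\begin{lem}
\label{square}
The number of $Q\in\cQ(A)$ with $p^2\mid\Delta_Q$ for some $p>A^{1/4}$ is
$O(A^{29/5})$.
\end{lem}

\begin{proof}
Suppose first that $p>A^{5/4}$. As $\Delta_Q\ll A^3$, there are $O(A^{7/4})$
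possible values of $\Delta_Q$. We have the identity
\[
(4a_{11}a_{22}-a_{12}^2)(4a_{11}a_{33}-a_{13}^2)
=4a_{11}\Delta_Q+(2a_{11}a_{23}-a_{12}a_{13})^2.
\]
There are $O(A^5)$ forms for which $a_{11}$ or the left-hand side vanishes.
For the others, the divisor bound shows that
$\Delta_Q,a_{11},a_{12},a_{13},a_{23}$ determine $(a_{22},a_{33})$ up to
$O(A^{1/20})$ possibilities. This gives $O(A^{29/5})$ forms.

Now let $A^{1/4}<p\leq A^{5/4}$, with $A$ large. There is a vector
$v\notin p\Z^3$ in the kernel of $Q$ modulo $p$ such that $p^2\mid Q(v)$.
Indeed, this follows from~\eqref{kernel} in rank $2$, and in smaller rank any
primitive zero of $Q$ will do. Thus $Q$ takes integer values on $\Z^3+\Z v/p$,
which is one of $O(p^2)$ lattices. Take a reduced basis of this lattice, so that
$|b_1|\leq|b_2|\leq|b_3|$ and $|b_1||b_2||b_3|\ll1/p$.

If $A|b_1|^2\geq1$, the integers $Q(b_i)$ and $Q(b_i,b_j)$ can be chosen in
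\[
\ll\prod_{i\leq j}A|b_i||b_j|\ll A^6p^{-4}
\]
ways. Summing over the lattices and over $p$ gives $O(A^{23/4})$.
If $A|b_1|^2<1$ then $Q(b_1)=0$, so $pb_1$ is an integer zero of length at most
$A^{3/4}$. By~\cite[Theorem~3]{lb} one has
$\sum_{Q\in\cQ(A)}N(Q,B)\ll A^5B$ for $2\leq B\leq A$. Hence this case also
yields $O(A^{23/4})$ forms.
\end{proof}

For $C\geq2$, let $\cD_C$ be the set of positive integers $D$ whose squarefull
part is at most $C$ and which satisfy $\sum_{p\mid D}1/\log p\leq C$.

\begin{lem}
\label{tight}
One has
\[
\lim_{C\to\infty}\limsup_{A\to\infty}
\PA\big(\Delta_Q\notin\cD_C\ \text{ or }\ \Delta_Q<A^3/C\big)=0.
\]
\end{lem}

\begin{proof}
We combine Lemma~\ref{sieve} with~\eqref{SH} throughout. As $C\to\infty$, the
compact sets $\{\langle Q\rangle\leq1,\ |\Delta_Q|\leq1/C\}\subset\R^6$
decrease to a null set. For large $C$ they can therefore be covered by finitely
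many cubes of arbitrarily small total volume. Dilating these cubes by $A$
disposes of the condition $\Delta_Q<A^3/C$.

There are $O(p^5)$ classes modulo $p$ with $p\mid\Delta_Q$, so
$\PA(p\mid\Delta_Q)\ll1/p$ for $p\leq A^{1/2}$. Only $O(1)$ larger primes
divide $\Delta_Q$. Hence $\sum_{p\mid\Delta_Q}1/\log p$ has bounded mean, and
it exceeds $C$ with probability $O(1/C)$.

There are $O(p^3)$ forms of rank at most $1$ modulo $p$. In view
of~\eqref{kernel}, there are thus $O(p^{10})$ classes modulo $p^2$ with
$p^2\mid\Delta_Q$. Using Lemma~\ref{square} for $p>A^{1/4}$, we find that
$p^2\mid\Delta_Q$ for some $p>w$ with probability $O(1/w)+o(1)$. For each fixed
$p\leq w$, the proportion of classes modulo $p^j$ with $p^j\mid\Delta_Q$ tends
to $0$ as $j\to\infty$. Choosing first $w$ and then $j$ large, we conclude that
the squarefull part is bounded with probability as close to $1$ as we please.
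\end{proof}

\section{Parametrisation of the conic}
\label{s3}

Let $Q_0:=x_1x_3-x_2^2$ and $\nu(u):=(u_1^2,u_1u_2,u_2^2)$. Then
$\Delta_{Q_0}=1$, the real zeros of $Q_0$ are the vectors $\pm\nu(u)$, and
\begin{equation}
\label{det}
Q_0(\nu(u),\nu(u'))=\det(u,u')^2.
\end{equation}
The group $H:=\SL_2(\R)$ acts on $\R^3$ through the representation $\sigma$
given by $\sigma(h)\nu(u)=\nu(hu)$. The group $\SO(Q_0)(\R)$ is the union of
$\sigma(H)$ and $\sigma(H)\,\mathrm{diag}(-1,1,-1)$.

Let $X=\SL_3(\R)/\SL_3(\Z)$ be the space of lattices of covolume $1$ in $\R^3$,
with invariant probability measure $\mu_X$. We abbreviate $\sigma(h)\Lambda$ to
$h\Lambda$. For a positive integer $D$, let $E(D)$ be the set of $\Lambda\in X$
on which $D^{1/3}Q_0$ is a primitive isotropic integral form. This form has
discriminant $D$.

\begin{lem}
\label{orbits}
The set $E(D)$ is a finite union of $H$-orbits. Each orbit contains a lattice
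$tP$ with $t>0$ and $P\subset\Q^3$.
\end{lem}

\begin{proof}
Let $g\Z^3\in E(D)$ with $g\in\SL_3(\R)$. The form $Q=D^{1/3}Q_0\circ g$ lies in
one of the finitely many classes of integer forms of discriminant $D$, and it
determines $g$ up to $\SO(Q_0)(\R)$. This proves the first assertion. Since $Q$
is isotropic, $Q\circ\gamma$ is a multiple of $Q_0$ for some
$\gamma\in\mathrm{GL}_3(\Q)$. Hence $g\gamma$ is a scalar multiple of an element
of $\SO(Q_0)(\R)$. We may take $P$ to be $\gamma^{-1}\Z^3$ or its image under
$\mathrm{diag}(-1,1,-1)$.
\end{proof}

For each $D$ we fix such representatives $tP$. We also fix $\ell=\ell(D)$ such
that each $P$ is preserved by the principal congruence subgroup $\Gamma(\ell)$
and satisfies $P\otimes\Z_p=\Z_p^3$ for $p\nmid\ell$. Put
$\Gamma_D:=\pm\Gamma(\ell)$. The stabiliser $\Stab(\Lambda)\subset H$ of any
$\Lambda\in E(D)$ is discrete and contains a conjugate of $\Gamma_D$. So the
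orbit $Y=H\Lambda$ is closed and carries an invariant probability measure
$\mu_Y$. Having fixed a Haar measure on $H$, we let $\vol Y$ be the covolume of
$\Stab(\Lambda)$, and $\vol E(D)$ the sum of the volumes of the orbits in
$E(D)$.

For a lattice $\Lambda\subset\R^3$ define
\[
U(\Lambda):=\{u\in\R^2/\{\pm1\}:\nu(u)\text{ is a primitive vector of }\Lambda\}.
\]
This set is in bijection with the isotropic lines spanned by vectors of
$\Lambda$. One has $U(h\Lambda)=hU(\Lambda)$ and
$U(t\Lambda)=t^{1/2}U(\Lambda)$. Functions on the plane will be even and regions
will be symmetric about $0$. Points are counted up to sign, while areas and
integrals are taken in $\R^2$.

\begin{lem}
\label{mean}
Let $\Lambda=g(tP)\in E(D)$ with $g\in H$, and let $Y=H\Lambda$.
\begin{enumerate}[\upshape (i)]
\item One has $U(\Lambda)=\{\pm\alpha(w)gw:w\in\Z^2_{\mathrm{prim}}\}$, where
$\alpha(w)>0$ depends only on $tP$ and on $w$ modulo $\ell$.
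\item Distinct $u,u'\in U(\Lambda)$ satisfy $|u||u'|\geq D^{-1/6}$.
\item There is $\kappa(\Lambda)>0$, depending only on $Y$, such that
\[
\#(U(\Lambda)\cap R\cS)=\big(\kappa(\Lambda)\area(\cS)+o(1)\big)R^2
\qquad(R\to\infty)
\]
for every bounded Jordan measurable $\cS$, and such that
\begin{equation}
\label{siegel}
\int_Y\sum_{u\in U(\Lambda')}\varphi(u)\dd\mu_Y(\Lambda')
=\kappa(\Lambda)\int\varphi
\end{equation}
for every Borel function $\varphi\geq0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) For primitive $w$ there is a unique $\alpha(w)>0$ such that
$\alpha(w)^2\nu(w)$ is primitive in $tP$. The function $\alpha$ is invariant
under $\Gamma(\ell)$, whose orbits on $\Z^2_{\mathrm{prim}}$ are the congruence
classes modulo $\ell$.

(ii) By~\eqref{det}, $D^{1/3}\det(u,u')^2$ is a positive integer.

(iii) The first formula follows from (i) on counting primitive vectors in each
congruence class by M\"obius inversion, as in~\cite[\S4]{sofos}. The resulting
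density does not depend on $g$. A plane lattice of covolume $1$ has $O(1+R^2)$
primitive vectors of length at most $R$. The left-hand side of~\eqref{siegel}
therefore defines a locally finite $H$-invariant measure on the punctured plane,
which must be a multiple of the area. To identify the multiple, take $\varphi$
to be the indicator of a disc of radius $R\to\infty$ and apply dominated
convergence.
\end{proof}

From now on we write $D=qn$, where $n$ is odd, squarefree and coprime to $q$,
and we put
\[
T:=2^{\omega(n)},\qquad\theta:=\prod_{p\mid n}(1+1/p).
\]
For $\Lambda\in E(qn)$, let $\cM(\Lambda)$ be the set of sublattices
$M\subset\Lambda$ of index $n$ on which the values of $D^{1/3}Q_0$ are divisible
by $n$. For $M,M'\in\cM(\Lambda)$ define
\[
M^*:=n^{-1/3}M,\qquad e(M,M'):=[M+M':M].
\]
The following is a variant of~\cite[Theorem~1]{hb}.

\begin{lem}
\label{split}
\begin{enumerate}[\upshape (i)]
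\item $\cM(\Lambda)$ has $T$ elements, and each satisfies $M^*\in E(q)$. For
fixed $M$, the map $M'\mapsto e(M,M')$ is a bijection from $\cM(\Lambda)$ to the
divisors of $n$.
\item Each $u\in U(\Lambda)$ lies in $U(M_0)$ for exactly one
$M_0\in\cM(\Lambda)$. For any $M\in\cM(\Lambda)$, the element of $U(M)$
proportional to $u$ is $e(M_0,M)^{1/2}u$. Consequently
\begin{equation}
\label{kappa}
\theta n^{1/3}\kappa(\Lambda)=\rho,\qquad\text{where}\quad
\rho:=\sum_{M\in\cM(\Lambda)}\kappa(M^*)\asymp_qT.
\end{equation}
\item Let $M$ be any lattice with $n^{-1/3}M\in E(q)$. The lattices
$\Lambda\in E(qn)$ with $M\in\cM(\Lambda)$ are the lattices
$M+\sum_{p\mid n}\Z v_p/p$, where $v_p\in M$ represents one of the $p+1$ points
on the conic $n^{-1}D^{1/3}Q_0=0$ in $\PP(M/pM)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $Q=D^{1/3}Q_0$ and let $p\mid n$. Since $p\|D$, the form $Q$ has rank $2$ on
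$\Lambda/p\Lambda$, and by~\eqref{kernel} no primitive zero reduces to the
kernel. As a primitive zero exists, the zero set of $Q$ in $\Lambda/p\Lambda$ is
a union of two distinct planes, and every primitive zero reduces to exactly one
of them.

An element of $\cM(\Lambda)$ is therefore a choice of one of the two planes for
each $p\mid n$, and $e(M,M')$ is the product of the primes at which the choices
differ. The form $Q/n$ on $M$ is integral and isotropic, with discriminant
$n^{-3}n^2D=q$. It is primitive at $p\mid n$ because $p\nmid q$, and at the other
primes because $Q$ is. This proves (i).

A primitive zero $v\in\Lambda$ lies in a unique $M_0$, and its least positive
multiple in $M$ is $e(M_0,M)v$. Thus the union of the sets $U(M)$ equals, with
multiplicities, the union of the sets $e^{1/2}U(\Lambda)$ over $e\mid n$.
Comparing densities yields~\eqref{kappa}.

For (iii), note that $Q/n$ is integral on $M$ and non-degenerate modulo each
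$p\mid n$. Every lattice containing $M$ with index $n$ has the shape
$M+\sum_{p\mid n}\Z v_p/p$, for unique points $v_p\in\PP(M/pM)$. The form $Q$ is
integral on it if and only if $p$ divides $Q(v_p)/n$ for all $p\mid n$. In that
case it has discriminant $qn$, and it is primitive and isotropic.
\end{proof}

For $M\in\cM(\Lambda)$ write $M^*=g(tP)$, where $g\in H$ and $tP$ is one of the
representatives fixed for $E(q)$. The group $\Gamma_M:=g\Gamma_qg^{-1}$ has
index $O_q(1)$ in $\Stab(M)$. By Lemma~\ref{split}, the groups $\Stab(M)$ and
$\Stab(\Lambda)$ are commensurable.

\begin{lem}
\label{vol}
\begin{enumerate}[\upshape (i)]
\item $\vol E(qn)=\vol E(q)\prod_{p\mid n}\frac{p+1}2$.
\item $[\Gamma_M:\Gamma_M\cap\Stab(M+M')]\gg_q e(M,M')$ for
$M,M'\in\cM(\Lambda)$.
\item Every orbit $Y\subset E(qn)$ satisfies $\vol Y\gg_qn/T$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The group $H$ acts on the set of pairs $(\Lambda,M)$ with $\Lambda\in E(qn)$
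and $M\in\cM(\Lambda)$. This set maps equivariantly to $E(qn)$ with fibres of
size $T$, and to $E(q)$ with fibres of size $\prod_{p\mid n}(p+1)$. Computing its
total volume in both ways, by the orbit--stabiliser theorem, gives the formula.

(ii) Let $e=e(M,M')$ and $\ell=\ell(q)$. In the notation of
Lemma~\ref{split}(iii) we have $M+M'=M+\sum_{p\mid e}\Z v_p/p$. Identify $M$
with $P$. For $p\mid e$ and $p\nmid\ell$, the conic in $\PP(M/pM)$ becomes
$\nu(\PP^1(\F_p))$. The group $\Gamma(\ell)$ surjects onto the product of the
groups $\SL_2(\F_p)$ over these primes. So the $\Gamma_M$-orbit of $M+M'$ has at
least $\prod_{p\mid e,\,p\nmid\ell}(p+1)\geq e/\ell$ elements.

(iii) Take $e=n$ in (ii), so that $M+M'=\Lambda$. Then
$\Gamma_M\cap\Stab(\Lambda)$ has covolume $\gg_qn$. Its index in
$\Stab(\Lambda)$ is $O_q(T)$, because $\Stab(\Lambda)$ permutes $\cM(\Lambda)$.
\end{proof}

\section{Correlations of lattice points}
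\label{s4}

In this section $q$ is fixed and $\Lambda\in E(qn)$. If a function of $h\in H$ is
right invariant under a subgroup $\Gamma'$ of finite index in $\Stab(\Lambda)$,
we denote by $\E$ its mean over $H/\Gamma'$. This does not depend on the choice
of $\Gamma'$. We first prove a bound that is uniform over all pairs of
sublattices.

\begin{lem}
\label{pair}
For $M,M'\in\cM(\Lambda)$ and $r>0$ one has
\[
\E\,\#\{(u,u')\in U(M^*)\times U(M'^*):|hu|,|hu'|\leq r,\ \det(u,u')\neq0\}
\ll_qr^4.
\]
\end{lem}

\begin{proof}
Let $\Gamma'=\Gamma_M\cap\Stab(M')\cap\Stab(\Lambda)$. By Lemma~\ref{mean}(i), the
set $U(M^*)$ is a finite union of $\Gamma'$-orbits. Let $u$ represent one of them,
with stabiliser $\Gamma'_u$, and let $W\subset H$ be the unipotent group fixing
$u$. Then $\Gamma'_u=\pm(\Gamma'\cap W)$, and $\Gamma'\cap W$ is a lattice in $W$.
Let $F(h)$ be the number of $u'\in U(M'^*)$ with $|hu'|\leq r$ and
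$\det(u,u')\neq0$. After unfolding, the orbit of $u$ contributes
\[
\frac1{\vol(H/\Gamma')}\int_{H/\Gamma'_u}\mathbf{1}_{|hu|\leq r}\,F(h)\dd h.
\]
In this integral we may replace $F(h)$ by the mean of $F(hw)$ over
$w\in W/(\Gamma'\cap W)$. It suffices to show that this mean is $O_q(r^2)$, since
folding back and applying~\eqref{siegel} then gives a second factor $O_q(r^2)$.

By Lemma~\ref{mean}(i), the set $hU(M'^*)$ is contained in $O_q(1)$ plane lattices
of covolume $\gg_q1$. Each of them contains a non-zero multiple of $hu$, because
$M$ and $M'$ are commensurable. After a rotation, $hu$ is horizontal and such a
lattice has a basis $(a,0),(b,c)$ with $a,c>0$. The group $hWh^{-1}$ consists of
the horizontal shears. There are at most $2r/c$ rows of the lattice at non-zero
height in $[-r,r]$. On average over the shears, each of these has $2r/a$ points
with first coordinate in $[-r,r]$. The lattice therefore contributes at most
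$4r^2/(ac)\ll_qr^2$.
\end{proof}

For higher correlations we use the following result, stated here for left
actions.

\begin{thm}[{\cite[Theorem~1.3]{emv}}]
\label{EMV}
Let $G$ be the group of real points of a semisimple $\Q$-group and let $\Gamma$ be
a congruence subgroup. Let $H'\subset G$ be a connected semisimple subgroup without
compact factors, whose Lie algebra has trivial centraliser in the Lie algebra
$\mathfrak g$ of $G$. There are $\delta,d>0$, depending only on $G$ and $H'$, and
$V_0>0$, depending also on $\Gamma$, with the following property. If $\mu$ is the
invariant probability measure on a closed orbit $H'x_0\subset G/\Gamma$ and
$V\geq V_0$, then there is a group $S$ with $H'\subset S\subset G$ such that $Sx_0$
is closed of volume at most $V$, and its invariant probability measure satisfies
\[
|\mu(\Psi)-\mu_{Sx_0}(\Psi)|\leq V^{-\delta}\,\mathrm{Sob}_d(\Psi)
\qquad\text{for all }\Psi\in C_c^\infty(G/\Gamma).
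\]
\end{thm}

Here $\mathrm{Sob}_d(\Psi)^2=\sum_\partial\|\mathrm{ht}^d\,\partial\Psi\|_2^2$,
where $\partial$ runs over the monomials of degree at most $d$ in a basis of
$\mathfrak g$. The height $\mathrm{ht}(g\Gamma)$ is the reciprocal of the length of
a shortest non-zero vector of $\mathrm{Ad}(g)\mathfrak g_\Z$;
see~\cite[\S3]{emv}. It matters for us that $\delta$ and $d$ are independent of
$\Gamma$.

Fix $\psi\in C_c^\infty(X)$ with $\psi\geq0$, and fix an even function
$\varphi\in C_c^\infty(\R^2\setminus\{0\})$ with $0\leq\varphi\leq1$. With $\rho$ as
in~\eqref{kappa}, define
\[
f(L):=\sum_{u\in U(L)}\varphi(\rho^{1/2}u)\qquad(L\in E(q)).
\]
When $T$ is large in terms of $q$ and $\varphi$, Lemma~\ref{mean}(ii) shows that at
most one term is non-zero, so that $0\leq f\leq1$. By~\eqref{siegel},
\begin{equation}
\label{first}
\E f(hM^*)=\frac{\kappa(M^*)}{\rho}\int\varphi\ll_q\frac1T,
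\qquad
\sum_{M\in\cM(\Lambda)}\E f(hM^*)=\int\varphi.
\end{equation}

\begin{lem}
\label{factor}
\begin{enumerate}[\upshape (i)]
\item As $n\to\infty$ one has $\mu_Y(\psi)\to\mu_X(\psi)$, uniformly over the orbits
$Y\subset E(qn)$.
\item For each $k\geq1$ there is $K\geq1$, depending only on $k$, such that the
following holds when $T$ is large in terms of $k,q,\varphi$. For any
$M_1,\dots,M_k\in\cM(\Lambda)$ there is a partition $\pi$ of $\{1,\dots,k\}$ such that
$e(M_i,M_j)\leq T^K$ whenever $i,j$ lie in the same block, and
\[
\E\Big(\psi(h\Lambda)\prod_{j=1}^kf(hM_j^*)\Big)
=\mu_X(\psi)\prod_{b\in\pi}\E\Big(\prod_{j\in b}f(hM_j^*)\Big)+O_q(T^{-k-1}).
\]
\end{enumerate}
\end{lem}

\begin{proof}
For $k\geq0$ take
\[
G=\SL_3(\R)\times H^k,\qquad\Gamma=\SL_3(\Z)\times\Gamma_q^k,\qquad
H'=\{(\sigma(h),h,\dots,h):h\in H\}.
\]
Number the factors $0,\dots,k$. Write $M_j^*=g_j(t_jP_j)$ and
$x_0=(\Lambda,g_1\Gamma_q,\dots,g_k\Gamma_q)$. The stabilisers of the coordinates are
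commensurable lattices in $H$, so $H'x_0$ is closed of finite volume.

We determine the intermediate groups. As a module over
$\mathrm{Lie}(H')\cong\mathfrak{sl}_2$,
\[
\mathfrak g=\mathfrak m\oplus(\mathfrak{sl}_2\otimes\R^{k+1}),
\]
where $\mathfrak m\subset\mathfrak{sl}_3$ is irreducible of dimension $5$ and
generates $\mathfrak{sl}_3$. There is no trivial summand, so Theorem~\ref{EMV}
applies. An intermediate Lie algebra is a submodule. It is therefore the sum of $0$ or
$\mathfrak m$ with $\mathfrak{sl}_2\otimes\mathcal A$, for a subspace
$\mathcal A\subset\R^{k+1}$. This subspace contains $(1,\dots,1)$ and is closed under
coordinatewise multiplication. Hence it consists of the vectors that are constant on
the blocks of a partition of $\{0,\dots,k\}$. If $\mathfrak m$ occurs then $\{0\}$ is a
block.

It follows that the identity component $S^\circ$ of the group $S$ in Theorem~\ref{EMV}
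is a product over the blocks. Each factor is the diagonal image of $H$, except that the
block $\{0\}$ may carry $\SL_3(\R)$. The orbit $S^\circ x_0$ is the corresponding product
of orbits. Each of these has volume $\gg1$, by the definition of $\Gamma_q$ and
Lemma~\ref{vol}(iii), once $n$ is large. Thus each has volume $O(V)$.

If $S^\circ$ does not contain $\SL_3(\R)$, then Lemma~\ref{vol}(iii), applied to the
block of $0$, gives $V\gg_qn/T$. We shall choose $V=o(n/T)$, which excludes this case.
Part (i) follows on taking $k=0$ and $V=(n/T)^{1/2}$.

For (ii) we take $V=T^{K-1}$, with $K>1$ to be specified. Since $n\geq\omega(n)!$, we
have $V=o(n/T)$ as $T\to\infty$. So $S^\circ$ contains $\SL_3(\R)$, and its other blocks
form a partition $\pi$ of $\{1,\dots,k\}$. The normaliser of $S^\circ$ is
$S^\circ\cdot\{\pm1\}^k$, and $\{\pm1\}^k$ acts trivially on $G/\Gamma$. Hence
$Sx_0=S^\circ x_0$. If $i$ and $j$ lie in the same block, the stabiliser for that block is
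contained in $\Gamma_{M_i}\cap\Stab(M_i+M_j)$. Lemma~\ref{vol}(ii) then gives
$e(M_i,M_j)\ll_qV$, and therefore $e(M_i,M_j)\leq T^K$ for large $T$.

Now consider the smooth function
\[
\Psi(\Lambda',h_1\Gamma_q,\dots,h_k\Gamma_q)
=\psi(\Lambda')\prod_{j=1}^kf\big(h_j(t_jP_j)\big).
\]
Its integrals over $H'x_0$ and $Sx_0$ are the two expressions to be compared. On its
support each lattice $h_j\Z^2$ has a primitive vector of length $\asymp_qT^{-1/2}$, by
Lemma~\ref{mean}(i), and for large $T$ this is its shortest vector. So the support is
compact, and $\mathrm{ht}\ll_qT$ on it.

Differentiating $f$ along $\mathfrak{sl}_2$ amounts to applying a linear vector field to
$\varphi$, and such fields commute with dilations. As at most one point of $U(L)$ is
involved, the derivatives of $\Psi$ of order at most $d$ are $O(1)$. Hence
$\mathrm{Sob}_d(\Psi)\ll_qT^d$, and the choice $K=1+(d+k+1)/\delta$ completes the proof.
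\end{proof}

\section{The Poisson limit}
\label{s5}

Fix $C\geq2$. In this section $Y$ runs over the orbits in $E(D)$ with $D\in\cD_C$, and all
limits as $\omega(D)\to\infty$ are uniform in $D$ and $Y$. For $\Lambda\in Y$ put
\[
\Xi(\Lambda):=\kappa(\Lambda)^{1/2}U(\Lambda).
\]
By~\eqref{siegel}, the $\mu_Y$-mean of $\sum_{\xi\in\Xi(\Lambda)}\chi(\xi)$ is $\int\chi$
for any $\chi\geq0$. We shall often combine this with the inequality
\begin{equation}
\label{lip}
\Big|\prod_i(1-a_i)-\prod_i(1-b_i)\Big|\leq\sum_i|a_i-b_i|\qquad(a_i,b_i\in[0,1]).
\end{equation}

\begin{prop}
\label{poisson}
Let $\psi\in C_c(X)$ be non-negative. Let $\Phi:\mathrm{supp}(\psi)\times\R^2\to[0,1]$ be
continuous, compactly supported and even in the second variable. Then, as
$\omega(D)\to\infty$,
\[
\int_Y\psi(\Lambda)\prod_{\xi\in\Xi(\Lambda)}\big(1-\Phi(\Lambda,\xi)\big)\dd\mu_Y
\longrightarrow
\int_X\psi(\Lambda)\exp\Big(-\int\Phi(\Lambda,\xi)\dd\xi\Big)\dd\mu_X.
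\]
\end{prop}

\begin{proof}
If $\Phi(\Lambda,\xi)$ is altered by at most $\chi(\xi)$, then by~\eqref{lip} each side
changes by at most $\max\psi\cdot\int\chi$. Using a fine partition of unity on $X$ and
smoothing, we may therefore assume that $\psi$ is smooth and that
$\Phi(\Lambda,\xi)=\varphi(\xi)$, with $\varphi$ as in \S\ref{s4}. Put
$\lambda=\int\varphi$.

\emph{Choice of parameters.}
Fix an integer $k_0\geq1$ and let $0<\eps<\frac12$. Let $K$ be admissible in
Lemma~\ref{factor}(ii) for all $k\leq k_0$, and put $\eta=1/(2k_0K)$. Choose $w\geq2$ such
that $Cp^{-\eta}\log p\leq\eps$ for all $p>w$. Let $n$ be the product of the primes $p>w$
with $p\|D$, and let $q=D/n$. Then $q\leq C\prod_{p\leq w}p$ takes finitely many values,
and $T\to\infty$. Since $D\in\cD_C$, we have $\sum_{p\mid n}p^{-\eta}\leq\eps$. This gives
\begin{equation}
\label{rankin}
\theta-1\leq\sum_{e\mid n,\ e>1}e^{-1/2}\leq2\eps,
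\qquad
\#\{e\mid n:e\leq y\}\leq y^\eta\prod_{p\mid n}(1+p^{-\eta})\leq2y^\eta.
\end{equation}

Fix $\Lambda\in Y$ and write $f_M=f(hM^*)$ for $M\in\cM(\Lambda)$.
Lemma~\ref{split}(ii) shows that, for large $T$,
\[
\prod_{M}(1-f_M)
=\prod_{e\mid n}\ \prod_{\xi\in\Xi(h\Lambda)}\Big(1-\varphi\big((e\theta)^{1/2}\xi\big)\Big).
\]
By~\eqref{lip} and~\eqref{rankin} it follows that
\begin{multline}
\label{replace}
\E\Big|\prod_M(1-f_M)-\prod_{\xi\in\Xi(h\Lambda)}(1-\varphi(\xi))\Big|\\
\leq\int|\varphi(\theta^{1/2}\xi)-\varphi(\xi)|\dd\xi
+\sum_{e\mid n,\ e>1}\frac{\lambda}{e}\ll\eps.
\end{multline}

\emph{Clusters.}
For $1\leq j\leq k_0$, let $\Sigma_j$ be the sum of $\E(f_{M_1}\cdots f_{M_j})$ over all
$j$-tuples of distinct elements of $\cM(\Lambda)$ with $e(M_i,M_{i'})\leq T^K$ for all
$i,i'$. Then $\Sigma_1=\lambda$ by~\eqref{first}. We claim that
\begin{equation}
\label{cluster}
\Sigma_j=O(\eps)+O_q(T^{-1/2})\qquad(2\leq j\leq k_0).
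\end{equation}
Let $\varphi$ be supported in $|\xi|\leq R$. The product $f_{M_1}\cdots f_{M_j}$ is at most
$1$, and it vanishes unless there are $u_i\in U(hM_i^*)$ with $|u_i|\leq R\rho^{-1/2}$ for
all $i$.

Consider first the event that two of the $u_i$ are not proportional. By Lemma~\ref{pair}
it has probability $O_q(T^{-2})$ for each tuple. By Lemma~\ref{split}(i)
and~\eqref{rankin}, the number of tuples is at most $T(2T^{K\eta})^{j-1}\ll T^{3/2}$. The
total contribution is $O_q(T^{-1/2})$.

Suppose next that all the $u_i$ are proportional. Then Lemma~\ref{split}(ii) gives
$\rho^{1/2}u_i=(e_i\theta)^{1/2}\xi$, for a single $\xi\in\Xi(h\Lambda)$ and distinct
divisors $e_i$ of $n$. These data determine the tuple. Let $e=\max e_i$, so that $e>1$ and
$|\xi|^2\leq R^2/e$. For given $e$, the mean number of such $\xi$ is $O(1/e)$. The number of
choices of $(e_1,\dots,e_j)$ is at most $j(2e^\eta)^{j-1}\ll e^{1/2}$. Summing over $e$ by
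means of~\eqref{rankin} gives $O(\eps)$, with a constant independent of $q$. This
proves~\eqref{cluster}.

\emph{Factorial moments.}
Let $s_k$ be the sum of $f_{M_1}\cdots f_{M_k}$ over all $k$-tuples of distinct elements of
$\cM(\Lambda)$, with $s_0=1$. We show that
\begin{equation}
\label{moments}
\E\big(\psi(h\Lambda)s_k\big)=\mu_X(\psi)\lambda^k+O(\eps)+o(1)\qquad(0\leq k\leq k_0).
\end{equation}
For $k=0$ this is Lemma~\ref{factor}(i). For $k\geq1$, apply Lemma~\ref{factor}(ii) to each
tuple. The error terms add up to $O_q(1/T)$. The tuples that yield a given partition $\pi$
contribute at most $\mu_X(\psi)\prod_{b\in\pi}\Sigma_{\#b}$. By~\eqref{cluster}, this is
$O(\eps)+o(1)$ unless all blocks of $\pi$ are singletons.

The remaining tuples contribute $\mu_X(\psi)\sum\prod_j\E f_{M_j}$. They include every tuple
with $e(M_i,M_j)>T^K$ for all $i\neq j$. So, by~\eqref{rankin}, only $O(T^{k-1/2})$ elements
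of $\cM(\Lambda)^k$ are missing from the sum. In view of~\eqref{first}, the sum equals
$\lambda^k+O_q(T^{-1/2})$, and~\eqref{moments} follows.

\emph{Conclusion.}
Since $0\leq f_M\leq1$, Bonferroni's inequalities give
\[
\Big|\prod_M(1-f_M)-\sum_{k<k_0}\frac{(-1)^ks_k}{k!}\Big|\leq\frac{s_{k_0}}{k_0!}.
\]
The same inequality holds with $\exp(-\lambda)$ in place of the product and $\lambda^k$ in
place of $s_k$. By~\eqref{replace} and~\eqref{moments}, the absolute difference between the
two sides in the proposition has upper limit at most
$2\mu_X(\psi)\lambda^{k_0}/k_0!+O_{k_0}(\eps)$. Let $\eps\to0$ and then $k_0\to\infty$.
\end{proof}

The $H$-invariance of $\mu_Y$ allows us to pass from bounded regions to regions of any size.

\begin{prop}
\label{lln}
Let $\cS\subset\R^2$ be a symmetric star-shaped region with positive continuous radial
function. Then
\[
\frac1{R^2}\int_Y\big|\#(\Xi(\Lambda)\cap R\cS)-R^2\area(\cS)\big|\dd\mu_Y\longrightarrow0
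\]
as $\min\{R,\omega(D)\}\to\infty$.
\end{prop}

\begin{proof}
By a wedge we mean the union of a triangle that has a vertex at $0$ with its negative. Let
$Z$ be the number of points of $\Xi(\Lambda)$ in a fixed wedge of area $t$. Apply
Proposition~\ref{poisson} with $\psi\leq1$ and $\mu_X(\psi)$ close to $1$, and with $\Phi$
close in $L^1$ to $1-z$ times the indicator of the wedge. Since $\mu_Y(\psi)\to\mu_X(\psi)$,
we find that the mean of $z^Z$ tends to $\exp((z-1)t)$ for $0\leq z\leq1$. So $Z$ converges
in law to a Poisson variable $Z_\infty$ of mean $t$. As $Z$ has mean exactly $t$, we have
\[
\int_Y|Z-t|\dd\mu_Y=2\int_Y\max\{t-Z,0\}\dd\mu_Y.
\]
The integrand on the right is bounded. Hence this tends to the mean of $|Z_\infty-t|$, which
is at most $t^{1/2}$. All wedges of area $t$ are equivalent under $H$, so the integral is the
same for each of them.

Approximate $\cS$ by a finite union $\cS'$ of wedges with disjoint interiors. By subdividing
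the outer edges, we can cut $R\cS'$ into at most $R^2\area(\cS')/t$ wedges of area $t$ and a
remainder of area $O_{\cS'}(t)$. Any region contributes at most twice its area to the
integral in the proposition. The upper limit in question is therefore at most
$t^{-1/2}\area(\cS')+2\area(\cS\triangle\cS')$, which can be made arbitrarily small.
\end{proof}

\section{The proofs of Theorems~\ref{t1}--\ref{t3}}
\label{s6}

Let $\cV=\{Q_0\circ g:g\in\SL_3(\R)\}$. This is the closed set of indefinite real forms of
discriminant $1$. Each point of $\cV$ has a neighbourhood $\Omega$ with a smooth map
$s:\Omega\to\SL_3(\R)$ satisfying $Q_0\circ s(F)=F$. If $\Omega$ and the neighbourhood $\cO$
of $1$ in $H$ are small enough, then
\[
(h,F)\longmapsto\Lambda_{h,F}:=\sigma(h)s(F)\Z^3
\]
is a diffeomorphism from $\cO\times\Omega$ onto an open subset of $X$. We call this a chart.
Normalise the invariant measure $\mathrm{d}F$ on $\cV$ so that
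$\mathrm{d}\mu_X=\mathrm{d}h\dd F$ in every chart, and put
\[
J(a):=\int_{\langle F\rangle\leq a}\dd F.
\]
The function $J$ is continuous, since the level sets of $\langle F\rangle$ are null, and it
vanishes for small $a$.

Let $\cQ_D(a)$ be the set of primitive isotropic integer forms with $\Delta_Q=D$ and
$\langle Q\rangle\leq aD^{1/3}$.

\begin{lem}
\label{fixedD}
Fix $C\geq2$, $\eps>0$ and a continuous compactly supported function
$\phi:[0,\infty)\to[0,1]$. The following statements hold uniformly for $0\leq a\leq C$.
\begin{enumerate}[\upshape (i)]
\item As $D\to\infty$ through integers with squarefull part at most $C$,
\[
\#\cQ_D(a)=(J(a)+o(1))\vol E(D).
\]
\item As $\omega(D)\to\infty$ with $D\in\cD_C$,
\[
\sum_{Q\in\cQ_D(a)}\ \prod_{x\in Z(Q)}\big(1-\phi(c_Q\|x\|)\big)
=\Big(J(a)\exp\Big(-\int_0^\infty\phi\Big)+o(1)\Big)\vol E(D).
\]
\item As $\min\{t,\omega(D)\}\to\infty$ with $D\in\cD_C$, the number of $Q\in\cQ_D(a)$ with
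$c_QB\geq t$ and $|N(Q,B)-c_QB|>\eps c_QB$ is $o(\vol E(D))$, uniformly in $B$.
\item If $D\in\cD_C$ and $Q\in\cQ_D(a)$ then $c_Q\asymp_C2^{\omega(D)}D^{-1/3}$.
\end{enumerate}
\end{lem}

\begin{proof}
The compact set $\{F\in\cV:\langle F\rangle\leq2C\}$ is covered by finitely many charts. We
work in one of them. The lattice $\Lambda_{h,F}$ lies in $E(D)$ if and only if
$Q=D^{1/3}F$ is a primitive isotropic integer form. Thus $E(D)$ meets the chart in disjoint
plaques $\cO\times\{F\}$, one for each such $Q$. The measure
$\sum_{Y\subset E(D)}(\vol Y)\mu_Y$ restricts to $\mathrm{d}h$ on each plaque.

Put $G_{h,F}(u)=\|s(F)^{-1}\nu(h^{-1}u)\|$, which is homogeneous of degree $2$. The region
$\cS_{h,F}=\{G_{h,F}\leq1\}$ has area $v(F)$ independent of $h$, and $v$ is continuous and
positive. Let $\Lambda=\Lambda_{h,F}$ lie on the plaque of $Q$. The points $x\in Z(Q)$
correspond bijectively to the $u\in U(\Lambda)$, with $\|x\|=G_{h,F}(u)$. Writing
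$\xi=\kappa(\Lambda)^{1/2}u$ and using Lemma~\ref{mean}(iii), we obtain
\begin{equation}
\label{dict}
\begin{gathered}
N(Q,B)=\#\big(\Xi(\Lambda)\cap(\kappa(\Lambda)B)^{1/2}\cS_{h,F}\big),\\
c_Q=\kappa(\Lambda)v(F),\qquad c_Q\|x\|=v(F)G_{h,F}(\xi).
\end{gathered}
\end{equation}

For (i) and (iv), let $n$ be the product of the odd primes with $p\|D$, so that
$q=D/n\leq2C$. Part (iv) follows from~\eqref{kappa} and~\eqref{dict}, because
$1\leq\theta\leq\exp(C)$ for $D\in\cD_C$.

Next take non-negative $\chi_1\in C_c(\cO)$ and $\chi_2\in C_c(\Omega)$ with $\int\chi_1=1$,
and define
\[
\psi(\Lambda_{h,F})=\chi_1(h)\chi_2(F),\qquad
\Phi(\Lambda_{h,F},\xi)=\phi\big(v(F)G_{h,F}(\xi)\big).
\]
The region $v(F)G_{h,F}\leq t$ has area $t$, so
$\int\Phi(\Lambda,\xi)\dd\xi=\int_0^\infty\phi$. Apply Proposition~\ref{poisson} to each orbit
$Y$, multiply by $\vol Y$ and sum. This gives
\begin{multline*}
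\sum_Q\chi_2(D^{-1/3}Q)\prod_{x\in Z(Q)}\big(1-\phi(c_Q\|x\|)\big)\\
=\Big(\exp\Big(-\int_0^\infty\phi\Big)\int\chi_2\dd F+o(1)\Big)\vol E(D),
\end{multline*}
where $Q$ runs over the primitive isotropic forms of discriminant $D$. By a partition of unity
the same holds for every non-negative $\chi_2\in C_c(\cV)$. Approximating the indicator of
$\langle F\rangle\leq a$ from above and below proves (ii) for each $a$. The convergence is
uniform because the sum is monotone in $a$ and $J$ is continuous. Part (i) is proved in the
same way, with $\phi=0$ and with Lemma~\ref{factor}(i) in place of
Proposition~\ref{poisson}.

For (iii), let $\eps'>0$ be small in terms of $\eps$. Take the charts so small that in each of
them $(1-\eps')\cS\subset\cS_{h,F}\subset(1+\eps')\cS$, where $\cS$ is a fixed one of these
regions. Consider the plaques on one orbit $Y$ and put $R^2=\kappa(\Lambda)B$, where
$\Lambda\in Y$. If one of them has $c_QB\geq t$, then $R^2\gg_Ct$. By Proposition~\ref{lln},
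outside a subset of $Y$ of measure $o(1)$, both of the regions $(1\pm\eps')R\cS$ contain
$(1+O(\eps'))R^2\area(\cS)$ points of $\Xi(\Lambda)$.

By~\eqref{dict} we therefore have $N(Q,B)=(1+O(\eps'))c_QB$, unless the whole plaque of $Q$ lies
in that subset. Each plaque has $\mu_Y$-measure $\vol(\cO)/\vol Y$, so this happens for
$o(\vol Y)$ plaques. Summing over $Y$ and over the charts proves (iii).
\end{proof}

It remains to sum over the discriminants.

\begin{lem}
\label{EK}
\begin{enumerate}[\upshape (i)]
\item The sum of $\vol E(D)$ over all $D\ll A^3$ with squarefull part at most $C$ is
$O_C(\#\cQ(A))$.
\item Under $\PA$, the variable $(\omega(\Delta_Q)-\cL)/\sqrt{\cL}$ converges in law to a standard
Gaussian.
\end{enumerate}
\end{lem}

\begin{proof}
Write $D=qn$, where $n$ is the product of the odd primes with $p\|D$. Then $q$ takes $O_C(1)$
values, and we fix one of them. Let $g(n)=\prod_{p\mid n}\frac12(1+1/p)$ if $n$ is squarefree and
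coprime to $2q$, and $g(n)=0$ otherwise. For the former $n$, Lemma~\ref{vol}(i) reads
$\vol E(qn)=ng(n)\vol E(q)$. The Selberg--Delange method~\cite[Theorem~7.18]{mv} gives
\begin{equation}
\label{SD}
\sum_{n\leq x}g(n)z^{\omega(n)}=x(\log x)^{z/2-1}\big(\lambda_q(z)+O_q(1/\log x)\big)
\end{equation}
uniformly for $|z|=1$, where $\lambda_q$ is continuous. Taking $z=1$ and using~\eqref{SH}
proves~(i).

Now fix $\tau\in\R$ and let $z=\exp(i\tau/\sqrt{\cL})$. For $x=yA^3$ with $y>0$ fixed, we have
\[
(\log x)^{(z-1)/2}=\exp\big((z-1)(\cL+O(1))\big)=\exp\big(i\tau\sqrt{\cL}-\tau^2/2+o(1)\big).
\]
Writing $\chi_\tau(D)=\exp\big(i\tau(\omega(D)-\cL)/\sqrt{\cL}\big)$, we deduce
from~\eqref{SD} that
\begin{equation}
\label{char}
\sum_{n\leq yA^3}g(n)\chi_\tau(qn)
=\big(\exp(-\tau^2/2)\lambda_q(1)y+o(1)\big)\frac{A^3}{\sqrt{3\log A}}.
\end{equation}

Consider the sum of $\chi_\tau(\Delta_Q)$ over those $Q\in\cQ(A)$ that have the given value of $q$
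and satisfy $\Delta_Q\geq A^3/C$. By Lemma~\ref{fixedD}(i) and part (i), it equals
\[
A^3\vol E(q)\sum_ng(n)\chi_\tau(qn)\,w_q(n/A^3)+o(\#\cQ(A)),
\]
where $w_q(y)=yJ((qy)^{-1/3})$ for $y\geq1/(qC)$ and $w_q(y)=0$ otherwise. The function $w_q$ is
piecewise continuous with compact support in $(0,\infty)$. Approximate it by step functions and
apply~\eqref{char}. The sum is then
\[
\big(\beta_q\exp(-\tau^2/2)+o(1)\big)\frac{A^6}{\sqrt{\log A}},
\]
with $\beta_q$ independent of $\tau$. Sum over $q$, compare with the case $\tau=0$, and let
$C\to\infty$ by means of Lemma~\ref{tight}. We find that the mean of $\chi_\tau(\Delta_Q)$ over
$\cQ(A)$ tends to $\exp(-\tau^2/2)$, and L\'evy's continuity theorem gives~(ii).
\end{proof}

Call $D\ll A^3$ \emph{typical} if $D\in\cD_C$, $D\geq A^3/C$ and $\omega(D)\geq\cL/2$. By
Lemmas~\ref{tight} and~\ref{EK}(ii),
\begin{equation}
\label{typical}
\lim_{C\to\infty}\limsup_{A\to\infty}\PA(\Delta_Q\text{ is not typical})=0.
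\end{equation}
For typical $D$, the forms in $\cQ(A)$ of discriminant $D$ constitute $\cQ_D(a)$ with
$a=AD^{-1/3}\leq C$.

\begin{proof}[Proof of Theorem~\ref{t1}]
Sum parts (i) and (ii) of Lemma~\ref{fixedD} over typical $D$. By Lemma~\ref{EK}(i), the error
terms add up to $o(\#\cQ(A))$. Together with~\eqref{typical}, this yields
\[
\frac1{\#\cQ(A)}\sum_{Q\in\cQ(A)}\ \prod_{x\in Z(Q)}\big(1-\phi(c_Q\|x\|)\big)
\longrightarrow\exp\Big(-\int_0^\infty\phi\Big).
\]
Both sides are monotone in $\phi$. The formula therefore extends to the step function that equals
$1-z_j$ on $(t_{j-1},t_j]$ and $0$ beyond $t_r$, for any $z_1,\dots,z_r\in[0,1]$. Thus the joint
probability generating function of the $r$ counts in the theorem tends to
$\prod_j\exp\big((z_j-1)(t_j-t_{j-1})\big)$. The continuity theorem for generating functions
finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
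If $\Delta_Q$ is typical, then Lemma~\ref{fixedD}(iv) gives
$c_Q\asymp_C2^{\omega(\Delta_Q)}/A$. By Theorem~\ref{t1}, the variable $\log(c_Qm(Q))$ is bounded in
probability. The first assertion now follows from~\eqref{typical}. It shows that
$\log(A/m(Q))-\omega(\Delta_Q)\log2$ is bounded in probability, so the second assertion follows from
Lemma~\ref{EK}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3}]
Choose $C$ so that the upper limit in~\eqref{typical} is less than $\eps/2$. Sum
Lemma~\ref{fixedD}(iii) over typical $D$ and use Lemma~\ref{EK}(i). For large $t$ and $A$, the
exceptional forms of typical discriminant then number at most $\frac12\eps\#\cQ(A)$, uniformly
in~$B$.
\end{proof}

\end{document}
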